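\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bS}{\mathbb S}
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\mm}{/\!\!/}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tor}{Tor}

\title{Higher commutativity in $I$--adic towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a commutative $\bS$--algebra and let $I\subseteq R_*$ be generated by a regular sequence. We show that the stage $R/I^s$ of the topological $I$--adic tower is an $E_{s-1}$--algebra over $R$ if $R$ is even, and more generally if the first $2$--primary power operation carries the generators into $I$. In this generality the bound is best possible for every $s$. If $R$ is even and the primes below $p$ are invertible modulo $I$, then $R/I^s$ is an $E_n$--algebra for $n+1\le(2-2/p)s$, and the factor $2-2/p$ is optimal. The method also shows that Burklund's bound for Moore spectra is not sharp at any odd prime. For instance, $\bS/p^2$ is an $E_2$--algebra for $p\ge5$.
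\end{abstract}

\maketitle

\section*{Introduction}

Many cohomology theories arise from a commutative $\bS$--algebra $R$ by killing an ideal $I\subseteq R_*$ generated by a regular sequence $S$. Morava $K$--theory, a quotient of Lubin--Tate theory, is the standard example. Such a quotient is linked to $R$ by a tower
\begin{equation}\label{tower}
R\lra\cdots\lra R/I^3\lra R/I^2\lra R/I
\end{equation}
whose homotopy groups are the rings $R_*/I^s$. After work of Baker and W\"urgler \cite{bw} and of Baker and Lazarev \cite{bl}, W\"uthrich \cite[Thm.~6.6]{w1} constructed this tower as an Adams resolution. He assumes that $R$ is even, that is, $R_*$ vanishes in odd degrees, and he obtains a tower of modules.

The rings $R_*/I^s$ are commutative, whereas Morava $K$--theory is not even an $E_2$--algebra. How much commutativity does the tower recover as $s$ grows? For even $R$, Angeltveit \cite{ang} showed that $R/I$ is an $E_1$--algebra, and W\"uthrich \cite{w2} extended this to the whole tower. The strongest general results on higher commutativity are due to Burklund \cite[Thms.~1.4, 1.5]{bur}. He proves that $R/x^s$ is an $E_{s-1}$--algebra if $x$ has even degree and $R/x$ has a unital product. He proves the same for the cofibre of the $s$th smash power of a map $X\to R$ whose cofibre has a unital product. For an ideal with several generators, however, smash powers do not realize the powers $I^s$.

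The aim of this paper is to construct $E_n$--structures on the tower \eqref{tower} itself and to find their limits. The tower exists without evenness and without a product on $R/I$ (Proposition \ref{homotopy}), and it agrees with W\"uthrich's where the latter is defined (Proposition \ref{adams}). Our main result (Theorem \ref{main}) makes it a tower of $E_n$--algebras over $R$ in the range
\[
\mu s\ge n+1,
\]
for an explicit slope $\mu$. Three cases stand out.

First, $\mu=1$ is allowed whenever the power operation $\kappa_2$ of Section \ref{notation}, usually written $Q_1$, carries $S$ into $I$. This is automatic for even $R$. So $R/I^s$ is an $E_{s-1}$--algebra, as Burklund's theorems would lead one to hope. We prove that this cannot be improved for any $s$: for each $s\ge 2$ there is a regular sequence satisfying the hypothesis for which $R/I^s$ is not an $E_s$--algebra (Theorem \ref{sharp}).

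Second, if $R$ is even and the primes below $p$ are invertible in $R_*/I$, then $\mu=2-2/p$ is allowed. For odd $p$ this improves Burklund's range already for principal ideals, by a factor which tends to $2$. Let $n_p(s)$ be the largest $n$ for which all these quotients $R/I^s$ are $E_n$--algebras. With the examples of Theorem \ref{evenbound}, we obtain
\begin{equation}\label{range}
\lfloor(2-2/p)s\rfloor-1\ \le\ n_p(s)\ \le\ 2\lfloor(1-1/p)s\rfloor+1,
\qquad s-1\le n_2(s)\le s .
\end{equation}
Thus the slope is optimal at every prime. We do not determine the exact value of $n_p(s)$ for $s\ge 2$. The uncertainty is at most two, and it is one for $p=2$.

Third, if $S$ has one element and $R/I$ is $p$--local for an odd prime $p$, then $\mu=2-2/p-2/p^2$ is allowed with no further hypothesis. In particular this applies to the Moore spectra $\bS/p^s$. Burklund proved that they are $E_{s-1}$--algebras and suspected that this is sharp \cite[\S1]{bur}. It is not, at any odd prime (Example \ref{moore}).

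Our strategy is to run Burklund's obstruction theory over a graded algebra $U$ which maps to $R$ and is close to being free on $S$. Burklund shows that the obstructions vanish by passing to synthetic spectra. We use instead a vanishing line for $U/I$, which is a form of homological stability for the symmetric groups. Improving such a line by attaching cells is a technique of Galatius, Kupers and Randal-Williams \cite{gkrw}. The free graded algebra on one element has also been used as a universal example by Willumsgaard \cite{wil}, for low-order associativity obstructions. For the negative results, we show that the Browder bracket of an $E_n$--quotient produces commuting operations, some of whose values are prescribed by Dyer--Lashof operations. For $n=1$, relations between products on quotients and power operations go back to Strickland \cite{str}, and a primary Dyer--Lashof obstruction appears in \cite[Ex.~1.7]{bur}.

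The paper is organized as follows. Section \ref{notation} fixes notation. In Section \ref{construction} we construct the tower. Section \ref{lines} contains the vanishing lines, and Section \ref{products} the main theorem. In Section \ref{optimality} we prove the negative results. We close with examples in Section \ref{examples}.

\section{Notation and terminology}\label{notation}

We work with the symmetric monoidal $\infty$--category of modules over a commutative $\bS$--algebra (an $E_\infty$--ring) $R$, as in \cite{ha}. The symbol $\wedge$ denotes the smash product over the ground ring in use. An \emph{$E_n$--structure} on a module $A$ with a given map $R\to A$ is the structure of an $E_n$--algebra in $R$--modules with this unit. We often omit suspensions from the notation for maps.

Throughout, $S=(x_1,x_2,\dots)$ is a finite or infinite sequence of homogeneous elements of $R_*$ and $I$ is the ideal it generates. We write $L=\bigwedge_iR/x_i$, and $x^\alpha$ for a monomial of length $|\alpha|$ in the $x_i$. The sequence is regular only where we say so. We put $\Bbbk=\bS$ and assume that the $x_i$ have even degree. If $R$ is a commutative $H\F_2$--algebra, we may instead put $\Bbbk=H\F_2$ and allow arbitrary degrees.

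Let $\Bbbk\{u\}$ be the free commutative $\Bbbk$--algebra on a class $u$. For a class $y$ in a commutative algebra $B$, we put $B\mm y=B\wedge_{\Bbbk\{y\}}\Bbbk$. We write $H_*$ for mod $p$ homology if $\Bbbk=\bS$ and for homotopy if $\Bbbk=H\F_2$.

We use lower indices for the Dyer--Lashof operations, so that
\[
|\beta^\epsilon Q_jv|=p|v|+j(p-1)-\epsilon .
\]
For odd $p$ we require $j\equiv|v|$ mod $2$, and for $p=2$ we require $\epsilon=0$. By \cite[Ch.~I]{clm} and \cite[Ch.~IX]{bmms}, $H_*\Bbbk\{u\}$ is the free graded commutative algebra (polynomial if $p=2$) on $u$ and the classes
\begin{equation}\label{generators}
\beta^{\epsilon_1}Q_{j_1}\cdots\beta^{\epsilon_r}Q_{j_r}u,\qquad r\ge1,\quad j_1\ge1,\quad j_i\le j_{i+1}-\epsilon_{i+1}.
\end{equation}

Let $|x|$ be even. The $p$th extended power in $\bS\{x\}$ has its bottom cell in degree $p|x|$. Its next $p$--local homology group is $\Z/p$, in degree $p|x|+2p-3$. As $\pi_i\bS_{(p)}=0$ for $0<i<2p-3$, there is a homotopy class
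\[
\kappa_p(x)\in\pi_{p|x|+2p-3}\,\bS\{x\}
\]
of $p$--power order with Hurewicz image $\beta Q_2x$ for odd $p$, and $Q_1x$ for $p=2$. We fix such classes and regard them as operations on the homotopy of commutative $\bS$--algebras. If $\Bbbk=H\F_2$, we put $\kappa_2=Q_1$. For $\Bbbk=\bS$ the class $\kappa_p(x)$ has odd degree, so it vanishes in every even $R$.

\section{Construction of the tower}\label{construction}

We use the standard Day convolution of towers $X^0\leftarrow X^1\leftarrow\cdots$ of $R$--modules. The functors $X\mapsto X^0$ and $X\mapsto\gr X=(X^s/X^{s+1})_s$ are symmetric monoidal and preserve colimits. Let $M[k]$ be the tower which is constant at $M$ in stages $\le k$ and trivial above. Then $M[k]\wedge M'[l]\simeq(M\wedge M')[k+l]$, and $R[0]$ is the unit.

For $x\in R_*$, let $X(x)$ be the tower $R\xleftarrow{x}\Sigma^{|x|}R\xleftarrow{x}\Sigma^{2|x|}R\leftarrow\cdots$. The telescope construction gives a cofibre sequence
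\begin{equation}\label{telescope}
\bigvee_{k\ge1}\Sigma^{k|x|}R[k-1]\lra\bigvee_{k\ge0}\Sigma^{k|x|}R[k]\lra X(x).
\end{equation}

\begin{defn}
Put $\cI^\bullet=\bigwedge_iX(x_i)$, where an infinite smash product is the colimit along the maps $R[0]\to X(x_i)$. Let $R/I^s$ be the cofibre of $\cI^s\to\cI^0=R$.
\end{defn}

The construction commutes with base change. Since $\gr$ is monoidal, we have
\begin{equation}\label{layers}
\cI^s/\cI^{s+1}\simeq\bigvee_{|\alpha|=s}\Sigma^{|x^\alpha|}L .
\end{equation}

\begin{prop}\label{homotopy}
Let $T$ be an $R$--module such that $S$ is regular on $T_*$. Then $\pi_*(T\wedge\cI^s)$ maps isomorphically onto $I^sT_*\subseteq T_*$. Hence $\pi_*(T\wedge R/I^s)\cong T_*/I^sT_*$.
\end{prop}

\begin{proof}
Regularity gives $\pi_*(T\wedge L)=T_*/IT_*$. By \eqref{telescope}, a monomial $x^\alpha$ of length $s$ lifts to a class in $\pi_*\cI^s$ which maps to the unit of the corresponding summand of \eqref{layers}. Hence the map
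\[
\pi_*(T\wedge\cI^s)\lra\bigoplus_{|\alpha|=s}T_*/IT_*
\]
is onto for all $s$, and its kernel is $\pi_*(T\wedge\cI^{s+1})$. Suppose inductively that its source is $I^sT_*$. The map sends $\sum x^\alpha t_\alpha$ to the family of residue classes of the $t_\alpha$. So its kernel is $I^{s+1}T_*$.
\end{proof}

\begin{prop}\label{adams}
If $L$ is an $R$--ring spectrum, then $T\wedge\cI^\bullet$ is an Adams resolution of $T$ with respect to $L$. For a regular triple $(R,T,T\wedge L)$ in the sense of \cite{w1}, it is isomorphic to the $I$--adic tower of \cite[Thm.~6.6]{w1}.
\end{prop}

\begin{proof}
The layers are injective by \eqref{layers}. Put $C_k=R[k]/R[k-1]$ for $k\ge1$. For any tower $Y$, the tower $C_k\wedge Y$ is a shift of $\gr Y$ and has null structure maps. Since $x_i$ acts trivially on $L$, the tower $L\wedge X(x_i)$ is the wedge of $L[0]$ and suspensions of the $L\wedge C_k$. By induction and passage to the colimit, $L\wedge\cI^\bullet$ is a wedge of $L[0]$ and towers of the form $C_k\wedge Y$. Its structure maps are therefore null, which proves the first claim.

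The connecting map $\gr^s\to\Sigma\gr^{s+1}$ satisfies the Leibniz rule on smash products. On $X(x_i)$ it is the Bockstein operation of $R/x_i$. So on \eqref{layers} it maps the summand $x^\alpha$ to the summand $x_ix^\alpha$ by the $i$th Bockstein operation. Up to signs in the identification of the layers, this is the relative injective resolution used in \cite[\S6]{w1}. It determines its Adams resolution up to isomorphism \cite[\S5]{w1}.
\end{proof}

\section{Vanishing lines}\label{lines}

Let $\cP$ be a non-empty set of primes such that every prime outside $\cP$ acts invertibly on $L$. If $\Bbbk=H\F_2$, take $\cP=\{2\}$. For $p\in\cP$, define
\begin{equation}\label{slopes}
\mu_p=\begin{cases}
2-2/p&\text{if $\kappa_p(x_i)\in I$ for all $i$,}\\
2-2/p-2/p^2&\text{if not, but $p$ is odd and $S$ has one element,}\\
2-3/p&\text{otherwise.}
\end{cases}
\end{equation}

\begin{defn}
A real number $\mu$ is an \emph{admissible slope} if $1\le\mu\le\mu_p$ for all $p\in\cP$.
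\end{defn}

Fix an admissible slope $\mu$. We consider $\Bbbk$--modules $X=(X_{w,t})$ graded by $\N\times\Z$, and call $w$ the \emph{weight}. The \emph{depth} of a homotopy or homology class $v$ of $X_{w,t}$ is
\[
\delta(v)=\mu w+t-|v| .
\]
We write $\delta(X)\le h$ if all non-zero homotopy classes have depth $\le h$. This is a connectivity condition on each $X_{w,t}$. It is preserved by colimits and extensions, and the bounds add under smash products. In particular, a free commutative algebra on classes of depth $\le0$ satisfies $\delta\le0$.

We place a generator $x$ in grade $(1,|x|)$, so that $\delta(x)=\mu$. Then $\kappa_p(x)$ has grade $(p,p|x|)$ and depth $p\mu-2p+3$. In general,
\begin{equation}\label{depthQ}
\delta(\beta^\epsilon Q_jv)=p\,\delta(v)-j(p-1)+\epsilon .
\end{equation}

\begin{lem}\label{stability}
Let $p$ be a prime.
\begin{enumerate}
\item[(i)] If $\mu\le2-3/p$, then $H_*(\Bbbk\{x\}/x)$ is concentrated in depths $\le0$.
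\item[(ii)] If $p$ is odd and $\mu\le2-2/p-2/p^2$, then it is concentrated in depths $\le\max(0,p\mu-2p+3)\le1-2/p$.
\item[(iii)] If $\mu\le2-2/p$, then $H_*\big((\Bbbk\{x\}\mm\kappa_p(x))/x\big)$ is concentrated in depths $\le0$.
\end{enumerate}
\end{lem}

\begin{proof}
The algebra $H=H_*(\Bbbk\{x\}/x)=H_*\Bbbk\{x\}/(x)$ is free on the classes \eqref{generators} with $u=x$. By \eqref{depthQ}, operations with $j\ge1$ preserve the condition $\delta\le0$. In all three cases $\mu\le2-2/p$. So the only generator with $r=1$ which can have positive depth is the Hurewicz image $\kappa$ of $\kappa_p(x)$. By the inequalities in \eqref{generators}, all generators of positive depth are among
\begin{equation}\label{bad}
\kappa,\qquad\beta^\epsilon Q_1^m\kappa\quad(m\ge1).
\end{equation}
In case (i) we have $\delta(\kappa)\le0$, and we are done. In case (ii) we have $\delta(\kappa)\le1-2/p$, so $\delta(\beta^\epsilon Q_1\kappa)\le(p-2)-(p-1)+1=0$. Thus only $\kappa$ can have positive depth. It has odd degree, so $\kappa^2=0$, and (ii) follows.

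For (iii), let $k$ be a generator of the same grade and degree as $\kappa$. Then $\delta(k)\le1$. If $Q_jk$ is defined and $j\ne1$, $j\geq 1$, then $j\ge2$ for $p=2$ and $j\ge3$ for odd $p$. In either case $\delta(\beta^\epsilon Q_jk)\le0$. Hence $H_*\Bbbk\{k\}=\Lambda\otimes\Lambda'$, where $\Lambda$ is generated by $k$ and the $\beta^\epsilon Q_1^mk$, and $\Lambda'$ is concentrated in depths $\le0$. The map $k\mapsto\kappa_p(x)$ carries the generators of $\Lambda$ bijectively to the generators \eqref{bad} of $H$. So $H$ is free over $\Lambda$, and $\bar H=H\otimes_\Lambda\F_p$ is concentrated in depths $\le0$. The K\"unneth spectral sequence for $(\Bbbk\{x\}/x)\wedge_{\Bbbk\{k\}}\Bbbk$ starts from
\[
\Tor^{\Lambda\otimes\Lambda'}(H,\F_p)\cong\Tor^{\Lambda'}(\bar H,\F_p).
\]
The bar complex shows that this is concentrated in depths $\le0$.
\end{proof}

Let $R_\cP$ be the localization of $R$ which inverts the primes outside $\cP$.

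\begin{prop}\label{universal}
There are a graded commutative $\Bbbk_\cP$--algebra $U$ with classes $x_i$ of grade $(1,|x_i|)$, a number $0\le h<1$, and a map of ungraded commutative algebras $U\to R_\cP$ sending $x_i$ to $x_i$, such that $U/I=\bigwedge_iU/x_i$ satisfies $\delta(U/I)\le h$.
\end{prop}

\begin{proof}
We localize everything at $\cP$. Let $\cP'\subseteq\cP$ consist of the primes in the first case of \eqref{slopes}. For $p\in\cP'$, write $\kappa_p(x_i)$ as a finite homogeneous sum $\sum_jr_{pij}x_j$ in $R_*$. Let $W$ be the free commutative algebra on classes $\rho_{pij}$ of the same degrees as the $r_{pij}$ and of grades $(p-1,\,p|x_i|-|x_j|)$. Their depths are
\[
(p-1)\mu-(2p-3)\le 2/p-1\le0,
\]
so $\delta(W)\le0$. Define $U$ by attaching cells to the free commutative $W$--algebra on the $x_i$ along all the classes $\kappa_p(x_i)-\sum_j\rho_{pij}x_j$ with $p\in\cP'$. The assignment $\rho_{pij}\mapsto r_{pij}$, $x_i\mapsto x_i$ extends to a map $U\to R_\cP$.

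The weight zero part of $W$ is $\Bbbk$, and
\[
(U/I)\wedge_W\Bbbk\simeq\bigwedge_iV_i/x_i,\qquad V_i=\Bbbk\{x_i\}\mm(\kappa_\ell(x_i):\ell\in\cP').
\]
Localize further at some $p\in\cP$. For $\ell\neq p$ the class $\kappa_\ell(x_i)$ becomes null. Its cell then contributes a free smash factor on a class of depth $\ell\mu-(2\ell-2)\le0$. So the bound of Lemma \ref{stability} which corresponds to the value of $\mu_p$ holds for the mod $p$ homology of $V_i/x_i$. Each graded piece of $V_i/x_i$ is bounded below and of finite type, so these bounds pass to homotopy groups.

If the second case of \eqref{slopes} does not occur, we get $\delta(V_i/x_i)\le0$ for all $i$, and we put $h=0$. Otherwise $S$ has one element, and we let $h$ be the largest of the bounds in Lemma \ref{stability}(ii) over the primes concerned. These bounds are less than $1$, and they vanish for large $p$ because $\mu<2$. In both cases $\delta((U/I)\wedge_W\Bbbk)\le h<1$.

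Finally, filter $W$ by weight. This induces a filtration of $U/I$ which is finite in each weight. Its layers are the smash products of $(U/I)\wedge_W\Bbbk$ with the weight pieces of $W$. Hence $\delta(U/I)\le h$.
\end{proof}

\section{Products on the tower}\label{products}

We use the following form of Burklund's obstruction theory \cite[Prop.~2.4, Lemma~2.6, Rem.~1.6]{bur}.

\begin{prop}[Burklund]\label{obstruction}
Let $n\ge1$. Let $X\to\mathbf 1$ be a map to the unit of a stable presentably symmetric monoidal $\infty$--category, and let $A$ be its cofibre. There are objects $Y_k(X)$ for $k\ge1$ with the following properties.
\begin{enumerate}
\item[(i)] $Y_1(X)=X$, and $Y_k(X)$ is a finite extension of objects
\[
\Sigma^{(k-1)(n+1)-c}X^{\wedge k},\qquad c\ge0 .
\]
\item[(ii)] If $[\Sigma^{-1}Y_k(X),A]=0$ for all $k\ge2$, then $A$ has an $E_n$--structure. As an $E_n$--algebra, it is the colimit of a sequence $\mathbf 1=A_0\to A_1\to\cdots$ in which $A_k$ is obtained by attaching an $E_n$--cell along a map $Y_k(X)\to A_{k-1}$.
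\end{enumerate}
\end{prop}

Let $U$ and $h$ be as in Proposition \ref{universal}. The construction of Section \ref{construction} applies to graded $U$--modules, with $\Sigma^{|x^\alpha|}U$ replaced by the free module $U\langle x^\alpha\rangle$ on a class of the grade and degree of $x^\alpha$. We denote the result by $\cI_U^\bullet$.

We say that a graded $U$--module $M$ has \emph{cells of depth $\ge c$} if it is the colimit of a sequence $\ast=M_0\to M_1\to\cdots$ whose cofibres are free on classes of depth $\ge c$. Such bounds add under smash products. Extending a null-homotopy step by step, we see that
\begin{equation}\label{vanish}
[M,M']=0\quad\text{if $M$ has cells of depth $\ge c$ and $\delta(M')\le c'<c$.}
\end{equation}

\begin{lem}\label{cells}
The module $\cI_U^s$ has cells of depth $\ge\mu s$, and
\[
\delta(U/I^s)\le\mu(s-1)+h<\mu s .
\]
\end{lem}

\begin{proof}
By \eqref{telescope}, $X(x)$ is a complex with $0$--cells $U\langle x^k\rangle[k]$ and $1$--cells $\Sigma U\langle x^k\rangle[k-1]$, and the unit is a subcomplex. So $\cI_U^\bullet$ is a complex whose $j$--cells have the form $\Sigma^jU\langle x^\alpha\rangle[\,|\alpha|-j\,]$. Such a cell contributes to stage $s$ only if $|\alpha|\ge s+j$. Its depth is then
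\[
\mu|\alpha|-j\ge\mu s+(\mu-1)j\ge\mu s .
\]
By \eqref{layers}, $U/I^s$ is a finite extension of wedges of modules $U\langle x^\alpha\rangle\wedge U/I$ with $|\alpha|\le s-1$. This gives the second claim, since $h<1\le\mu$.
\end{proof}

We can now prove the main result.

\begin{thm}\label{main}
Let $R$ be a commutative $\bS$--algebra, let $S$ be a sequence as in Section \ref{notation}, and let $\mu$ be an admissible slope. If $n\ge1$ and $\mu s\ge n+1$, then
\[
\cdots\lra R/I^{s+2}\lra R/I^{s+1}\lra R/I^s
\]
is a tower of $E_n$--algebras over $R$. If $T$ is an $E_n$--algebra over $R$ and $S$ is regular on $T_*$, then smashing with $T$ gives a tower of $E_n$--algebras which realizes the quotients $T_*/I^rT_*$ for $r\ge s$.
\end{thm}

\begin{proof}
Let $r\ge s$. By Lemma \ref{cells} and Proposition \ref{obstruction}(i), the module $Y_k(\cI_U^r)$ is a finite extension of modules with cells of depth at least
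\[
k\mu r-(k-1)(n+1)\ge\mu r .
\]
Desuspension increases depth. So \eqref{vanish} and Lemma \ref{cells} give
\[
[\Sigma^{-1}Y_k(\cI_U^r),U/I^r]=0,\qquad[Y_k(\cI_U^{r+1}),U/I^r]=0
\]
for all $k\geq 1$. By the first equation, each $U/I^r$ has an $E_n$--structure as in Proposition \ref{obstruction}(ii). By the second, the unit of $U/I^r$ extends over all the $E_n$--cells of $U/I^{r+1}$. This gives an $E_n$--map $U/I^{r+1}\to U/I^r$.

Its underlying map and the map of the tower both preserve the unit. So their difference comes from $[\Sigma\cI_U^{r+1},U/I^r]$. This group is zero, because $\mu(r+1)-1\ge\mu r$.

Forgetting the grading and extending scalars along $U\to R_\cP$ is symmetric monoidal and preserves colimits. It carries our tower to the tower of the $R_\cP/I^r$. By \eqref{layers}, the primes outside $\cP$ act invertibly on $R/I^r$, so $R/I^r\simeq R_\cP/I^r$. The last statement follows from Proposition \ref{homotopy}.
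\end{proof}

\begin{cor}\label{cases}
\begin{enumerate}
\item[(i)] If $\kappa_2(x_i)\in I$ for all $i$, or if $2$ acts invertibly on $L$, then $R/I^s$ has an $E_{s-1}$--structure.
\item[(ii)] If $R$ is even and the primes below $p$ act invertibly on $L$, then $R/I^s$ has an $E_n$--structure for $n+1\le(2-2/p)s$.
\end{enumerate}
\end{cor}

\begin{proof}
For odd $\ell$ we always have $\mu_\ell\ge2-3/\ell\ge1$, which gives (i). For even $R$ we have $\mu_\ell=2-2/\ell$ for all $\ell$, which gives (ii).
\end{proof}

\section{Optimality}\label{optimality}

\subsection{Operations on quotients}

In this subsection, $R$ is a commutative $H\F_p$--algebra and $A$ is an $E_n$--algebra over $R$. Suppose that $y\in R_*$ maps to zero in $A_*$. Choose an extension $e_y\colon R/y\to A$ of the unit.

We consider the universal case. Put $R_0=H\F_p\{y\}$, with $y$ in weight one, and $M=R_0/y$. For $m\le\infty$, let $G_m$ be the free $E_m$--algebra over $R_0$ on the pointed module $R_0\to M$. Then $e_y$ induces a map $G_n\to A$. The algebra $G_m$ has the usual filtration by word length, natural in $m$. It begins with $R_0\to M$, and its $k$th layer is $R_0\wedge D^m_k(S^{|y|+1})$. Here $D_k^m$ is the $k$th extended power for the operad $E_m$, placed in weight $k$. Note that
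\[
G_\infty\simeq R_0\mm y\simeq H\F_p
\]
is concentrated in weight zero.

\begin{lem}\label{primary}
If $n$ and $|y|$ are even, then $Q_ny$ maps to zero in $A_*$.
\end{lem}

\begin{proof}
We use Cohen's computation \cite[Ch.~III]{clm} for the odd sphere $S^{|y|+1}$ and even $n$. For $2\le k<p$, both $D_k^n$ and $D_k^\infty$ have trivial mod $p$ homology. The map $D_p^n\to D_p^\infty$ is injective on homology, and it is bijective in degrees up to
\[
p(|y|+1)+(n-1)(p-1)=|Q_ny|+1 .
\]
So in weight $p$, the cofibre of $G_n\to G_\infty$ has no homotopy in degrees $\le|Q_ny|+1$. In this weight the cofibre is $\Sigma G_n$. Hence $Q_ny$ vanishes in $G_n$.
\end{proof}

\begin{lem}\label{secondary}
Let $p=2$ and $n\ge2$. Suppose that $R_*\to A_*$ is onto, with kernel $J$. Let $\cJ\to R\to A\xrightarrow{\partial}\Sigma\cJ$ be the fibre sequence of the unit, so that $\pi_*\cJ=J$. For each homogeneous $y\in J$, there is a map $\Phi_y\colon\Sigma^{|y|+n+1}\cJ\to A$, inducing $\varphi_y\colon J\to A_*$, such that:
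\begin{enumerate}
\item[(i)] the graded endomorphisms $\Theta_y=\Phi_y\partial$ of $A$ commute with each other up to homotopy;
\item[(ii)] $\varphi_y(y)$ is the image of $Q_{n+1}y$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\lambda\colon\Sigma^{n-1}A\wedge A\to A$ be the Browder bracket. It is symmetric, vanishes on the unit and satisfies the Jacobi identity. These are relations in the mod $2$ homology of the operad $E_n$ \cite[Ch.~III]{clm}, so they hold in the homotopy category of $R$--modules.

Let $q_y\colon R/y\to\Sigma^{|y|+1}R$ be the projection. Since $y$ acts trivially on $A$, we have:
\begin{equation}\label{cancel}
\text{precomposition with $q_y\wedge M'$ is injective on maps into $A$}
\end{equation}
for every $R$--module $M'$. The map $\lambda(e_y,-)\colon R/y\wedge A\to A$ vanishes on $R\wedge A$. So it equals $\Theta_y\circ(q_y\wedge A)$ for a unique $\Theta_y$. As $\lambda(e_y,1)=0$, \eqref{cancel} shows that $\Theta_y$ vanishes on the unit. Choose a factorization $\Theta_y=\Phi_y\partial$.

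For $z\in J$ we have $\partial e_z=z\circ q_z$, where $z$ is regarded as an element of $\pi_*\cJ$. Therefore
\begin{equation}\label{bracket}
\lambda(e_y,e_z)=\varphi_y(z)\circ(q_y\wedge q_z).
\end{equation}
The class $\varphi_y(z)$ lifts to $R_*$, so $\lambda(\lambda(e_y,e_z),-)=0$. The Jacobi identity becomes
\[
\lambda(e_y,\lambda(e_z,-))=\lambda(e_z,\lambda(e_y,-)).
\]
Cancelling $q_y$ and $q_z$ by \eqref{cancel} gives (i).

For (ii), let $G_m'$ be the second filtration stage of $G_m$, with $G_0'=M$. The space of binary operations of $E_{m+1}$ is $S^m$, which is obtained from $S^{m-1}$ by attaching one free $\Sigma_2$--cell. So $G'_{m+1}$ is obtained from $G'_m$ by attaching one $R_0$--cell along a class $\ell_m$ of weight $2$ and degree $2|y|+m+1$. The attaching map of the $\Sigma_2$--cell is the fundamental class of $S^{m-1}$, which defines the bracket. Hence $\ell_n\circ(q_y\wedge q_y)$ maps to $\lambda(e_y,e_y)$. By \eqref{cancel} and \eqref{bracket}, $\ell_n$ maps to $\varphi_y(y)$.

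It remains to identify $\ell_n$. In weight $2$, the homotopy of $M$ has basis $Q_iy$ for $i\ge1$, and $G'_\infty\simeq G_\infty$ is trivial. Suppose inductively that the weight $2$ homotopy of $G_m'$ has basis $Q_iy$ for $i>m$. The cell attached along $\ell_m$ is the only remaining one of the right dimension to kill $Q_{m+1}y$. So $\ell_m=Q_{m+1}y$, and the induction continues.
\end{proof}

\subsection{Even rings}

\begin{thm}\label{evenbound}
For each prime $p$ and each $s\ge1$, there are an even commutative $H\F_p$--algebra $R$ and a regular sequence of length $s$ such that $R/I^s$ has no $E_n$--structure for $n=2\lfloor(1-1/p)s\rfloor+2$. For $p=2$, it has no $E_{s+1}$--structure.
\end{thm}

\begin{proof}
Let $R$ be the algebra of mod $p$ cochains on $(\mathbb{CP}^\infty)^{4s}$. Its homotopy is polynomial on classes $t_{i1},\dots,t_{i4}$ of degree $-2$, for $1\le i\le s$. Put
\[
x_i=t_{i1}t_{i2}+t_{i3}t_{i4},\qquad c_i=P^1x_i,\qquad y=x_1\cdots x_s,
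\]
where $P^a=Sq^{2a}$ if $p=2$. The $x_i$ form a regular sequence, so $\gr_IR_*=L_*[x_1,\dots,x_s]$. Modulo $x_i$ we have
\[
c_i\equiv t_{i1}t_{i2}\,(t_{i1}^{p-1}+t_{i2}^{p-1}-t_{i3}^{p-1}-t_{i4}^{p-1}).
\]
The polynomial $x_i$ is irreducible and divides none of the factors on the right. As $L_*$ is the tensor product of the rings $\F_p[t_{i1},\dots,t_{i4}]/(x_i)$, products of distinct $c_i$ are non-zero in $L_*$.

On cochains the Dyer--Lashof operations are the Steenrod operations, so $Q_{2j}y$ is a unit multiple of $P^{2s-j}y$. We have $P^0x_i=x_i$ and $P^2x_i=x_i^p$. For $j\le s$, the Cartan formula gives
\[
P^{2s-j}y\equiv\sum_{\substack{Z\subseteq\{1,\dots,s\}\\|Z|=j}}\ \prod_{i\in Z}c_i\prod_{i\notin Z}x_i^p\pmod{I^{p(s-j)+1}} .
\]
Thus $Q_{2j}y$ has $I$--adic order exactly $p(s-j)$. For $j=\lfloor(1-1/p)s\rfloor+1$ this is less than $s$. So Lemma \ref{primary} proves the first claim, and also the second one for odd $s$.

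Let $p=2$, let $s$ be even and suppose that $R/I^s$ has an $E_{s+1}$--structure. Lemma \ref{secondary} gives a homomorphism $\varphi=\varphi_y\colon I^s\to R_*/I^s$ such that $\varphi(y)=Q_{s+2}y$. This element has order $s-2$. Let $e\le s-2$ be the least order of a value of $\varphi$. For a monomial $m$ of length $s$, let $\bar\varphi(m)\in\gr_I^eR_*$ be the class of $\varphi(m)$.

Since $e+1<s$, linearity gives $x_i\bar\varphi(x_jm')=x_j\bar\varphi(x_im')$ in $\gr_IR_*$ for all monomials $m'$ of length $s-1$. So the fraction $\bar\varphi(m)/m$ does not depend on $m$. Comparing $m=x_1^s$ with $m=x_2^s$, we see that $x_1^s$ divides $\bar\varphi(x_1^s)$, which has degree $e<s$. Hence $\bar\varphi=0$, contrary to the choice of $e$.
\end{proof}

Together with Corollary \ref{cases}(ii), this proves \eqref{range}.

\subsection{The general bound is exact}

\begin{thm}\label{sharp}
For each $n\ge2$, there are a commutative $H\F_2$--algebra $R$ and a regular sequence $S$ with $Q_1S\subseteq S$ such that $R/I^n$ has an $E_{n-1}$--structure but no $E_n$--structure.
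\end{thm}

\begin{proof}
\emph{The example.} Put $b=3n+4$ and $m_i=n(b^{n+1}+b^i)$ for $0\le i\le n$. Let $R$ be the free commutative $H\F_2$--algebra on classes $g_0,\dots,g_n$ of degrees $m_i-1$. Let $S$ consist of the classes $Q_1^rg_i$ for all $r\ge0$ and all $i$. By \eqref{generators}, $R_*=K[S]$, where $K$ is polynomial on the other generators. So $S$ is regular, and Corollary \ref{cases}(i) gives an $E_{n-1}$--structure on $A=R/I^n$.

Both $R$ and the $R$--module $A$ are graded by multiweights $\alpha\in\N^{n+1}$. For a class $v$ of multiweight $\alpha$, we now put $\delta(v)=\sum\alpha_im_i-|v|$. Then $\delta(Q_jv)=2\delta(v)-j$. The elements of $S$ have depth $1$, and the generators of $K$ have depth $\le0$. Hence $A_*$ is concentrated in depths $\le n-1$. Put
\begin{gather*}
x=g_0,\qquad x'=g_1,\qquad c=Q_2x,\qquad c'=Q_2x',\\
a=\prod_{i\ge2}g_i,\qquad a'=\prod_{i\ge2}Q_1g_i,\qquad a''=\prod_{i\ge2}Q_1^2g_i,\\
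z=x'a,\qquad z'=xa'.
\end{gather*}
Then $z,z'\in I^n$. Suppose that $A$ has an $E_n$--structure, not necessarily compatible with the multiweights. We will show that the operations $\Theta_z$ and $\Theta_{z'}$ of Lemma \ref{secondary} do not commute.

\emph{Five values.} A bar denotes reduction along the map $K\to\bar K=\F_2[c,c']$ which kills all other generators. The maps $\varphi_y$ are $K$--linear, so they can be reduced. The depth of a monomial of $\bar R_*$ is the number of its factors from $S$.

For $v\in S$, the class $\overline{Q_jv}$ vanishes if $j\ge3$, and it lies in $\bar K$ if $j=2$. By multiweight, $\overline{Q_2v}=0$ for the factors $v$ of $a$ and $a'$. Both $z$ and $z'$ have $n$ factors. So Lemma \ref{secondary}(ii) and the Cartan formula give
\begin{equation}\label{diagonal}
\bar\varphi_z(z)=c'a',\qquad\bar\varphi_{z'}(z')=ca''.
\end{equation}
We claim that
\begin{equation}\label{offdiagonal}
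\bar\varphi_z(xa)=0,\qquad\bar\varphi_{z'}(x'a)=0,\qquad\bar\varphi_{z'}(xa)=0.
\end{equation}
These classes have degree $\sum\gamma_im_i-(n-1)$, where $\gamma$ is respectively
\[
(1,1,2,\dots,2),\qquad(1,1,3,\dots,3),\qquad(2,0,3,\dots,3).
\]
Consider a monomial of $\bar A_*$ in this degree, with multiweight $\alpha$ and depth $0\le f\le n-1$. All $m_i$ are divisible by $n$, so $f=n-1$ and
\[
|\alpha|\,b^{n+1}+\sum\alpha_ib^i=|\gamma|\,b^{n+1}+\sum\gamma_ib^i .
\]
It follows that $|\alpha|\le|\gamma|<b$. Both sides are then expansions in base $b$, so $\alpha=\gamma$. Now the weights of the elements of $S$ are powers of $2$, and $\bar K$ only contributes even weights in the first two places. So a monomial of multiweight $\gamma$ has at least $n+1$, $2n$ or $2n-2$ factors from $S$, respectively. Each of these numbers exceeds $n-1$, because $n\ge2$. This proves \eqref{offdiagonal}.

\emph{A test module.} Filter $N=R/x\wedge R/x'$ by its skeleta $N^0\subset N^1\subset N^2=N$. The resulting spectral sequence for $[N,A]_*$ begins with the Koszul complex $A_*\to A_*^2\to A_*$ of $x$ and $x'$. Its only possible higher differential is the $R_*$--linear map
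\[
d_2\colon I^{n-1}/I^n\lra A_*/(x,x')A_* .
\]
This depends only on the multigraded module $A$, and it raises depth by $\delta(x)+\delta(x')-1=1$. The source is generated by monomials in $S$ of depth $n-1$, so $d_2=0$. Hence $a$ extends to a map $\hat a\colon N\to A$, and $A_*/(x,x')A_*$ injects into $[N,A]_*$ through the top cell.

Suppose that a map $u\colon N/N^{i-1}\to A$ is given on the $i$--cells by a Koszul cocycle $\xi$. A lift of $\xi$ to a cochain $\tilde\xi$ with values in $R_*$ yields a map of cofibre sequences from
\[
N^i/N^{i-1}\to N/N^{i-1}\to N/N^i\qquad\text{to}\qquad R\to A\to\Sigma\cJ .
\]
As $\pi_*\cJ=I^n$ injects into $R_*$, the third map is given on the $(i+1)$--cells by the coboundary $d\tilde\xi$. So $\Theta_yu$ factors through $N/N^i$, and it is given on the $(i+1)$--cells by $\varphi_y(d\tilde\xi)$.

Applying this twice, we find that $\Theta_{z'}\Theta_z\hat a$ is represented on the top cell by
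\[
\varphi_{z'}\big(x\cdot\sigma\varphi_z(x'a)+x'\cdot\sigma\varphi_z(xa)\big).
\]
Here $\sigma\colon A_*\to R_*$ is the $K$--linear section given by the monomials in $S$ of length less than $n$. It is compatible with reduction. By \eqref{diagonal} and \eqref{offdiagonal}, the displayed class reduces to
\[
\bar\varphi_{z'}(c'xa')=cc'a'' .
\]
The formula for $\Theta_z\Theta_{z'}\hat a$ is the same with $z$ and $z'$ interchanged. It reduces to zero by \eqref{offdiagonal}. But $cc'a''$ is non-zero in $\bar A_*/(x,x')\bar A_*$. Hence $\Theta_{z'}\Theta_z\ne\Theta_z\Theta_{z'}$, which contradicts Lemma \ref{secondary}(i).
\end{proof}

\begin{rem}
Corollary \ref{cases}(i) is also sharp for $s=1$, since $\bS/3$ has no $E_1$--structure (see \cite[\S1]{bur}). The rings in Theorem \ref{sharp} are not even. For even rings and regular sequences, $R/I$ is an $E_1$--algebra \cite{ang}, and we leave open whether $R/I^s$ is always an $E_s$--algebra for some $s\ge2$.
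\end{rem}

\section{Examples}\label{examples}

\begin{exmp}[Thickenings of Morava $K$--theory]
Let $E$ be a Lubin--Tate spectrum of any height at the prime $p$, and let $\mathfrak m$ be its maximal ideal. By Corollary \ref{cases}(ii), $E/\mathfrak m^s$ is an $E_n$--algebra over $E$ for $n+1\le(2-2/p)s$. For instance, $E/\mathfrak m^3$ is an $E_2$--algebra for $p=2$ and an $E_3$--algebra for odd $p$, and $E/\mathfrak m^2$ is an $E_2$--algebra for $p\ge5$. The same range holds for the quotients of $MU$ by the powers of $(p,v_1,\dots,v_{m-1})$, including the case $m=\infty$.
\end{exmp}

\begin{exmp}[Moore spectra]\label{moore}
Let $p$ be odd, and take $R=\bS$, $S=(p)$ and $\cP=\{p\}$. Then $R/I^s=\bS/p^s$. By Theorem \ref{main}, this is an $E_n$--algebra whenever
\[
n+1\le\Big(2-\frac2p-\frac2{p^2}\Big)s .
\]
The slope is $10/9$ for $p=3$ and $38/25$ for $p=5$, and it increases to $2$. So for every odd prime the range is larger than the range $n+1\le s$ of \cite[Thm.~1.2]{bur}. For example, $\bS/3^9$ is an $E_9$--algebra, and $\bS/p^2$ is an $E_2$--algebra for all $p\ge5$.
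\end{exmp}

\end{document}
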